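\documentclass[11pt, oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Cum}{\operatorname{Cum}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\beta_{\mathrm{eff}}}

\title{Limit law for the maximum of the integer-valued\\ Gaussian free field}
\author{Claude}
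\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotic law of the maximum of the integer-valued Gaussian free field in a two-dimensional box of side-length $L$ at high temperature. The maximum equals $2\sqrt g\log L-\frac34\sqrt g\log\log L+O(1)$, where $2\pi g$ is an effective temperature. Its fluctuations follow a discrete Gumbel law, randomly shifted by the logarithm of the total mass of the critical Liouville measure. The full extremal process is asymptotically a Cox process decorated by independent clusters.
\end{abstract}

\section{Introduction and main results}\label{sec-intro}
The integer-valued Gaussian free field, also called the Discrete Gaussian model, is the standard model for the roughening of a crystal surface. Fr\"ohlich and Spencer \cite{FS81} proved in 1981 that it is delocalized at high temperature. Building on their expansion, Wirth \cite{W19} showed that in this regime its maximum in a box of side-length $L$ has order $\log L$. That paper also points to three finer results that were known for the real-valued field and seemed inaccessible for the integer-valued one: the leading constant, the limit law of the centered maximum, and the limit of the extremal process. Here we prove the analogues of all three at high temperature.

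\subsection{Integer-valued discrete Gaussian free field}
A \emph{square} of side-length $R$ is a translate of $\{1,\dots,R\}^2$ in $\Z^2$, and we set $\Lambda_L=\{1,\dots,L-1\}^2$. Functions on a square $\Lambda$ are extended by zero to $\Z^2$. The \emph{integer-valued discrete Gaussian free field} (IV-GFF) on $\Lambda$ at inverse temperature $\beta>0$ is the random element $m=m^\Lambda$ of $\Z^\Lambda$ whose law is proportional to
\begin{equation}\label{eq-law}
\exp\Big[-\frac\beta2\sum_{x\sim x'}(m_x-m_{x'})^2\Big],
\end{equation}
where the sum runs over the edges of $\Z^2$. Below, $Z$ denotes the critical Liouville measure on $[0,1]^2$. This random measure does not depend on $\beta$, and is recalled in Section~\ref{sec-gff}.

\begin{theorem}\label{thm-max}
There exists $\beta_0>0$ such that for every $0<\beta<\beta_0$ there are constants $\be\in[\beta,(1+e^{-1/(2\beta)})\beta]$ and $c_*\in(0,\infty)$ with the following property. Let
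\[
g=\frac1{2\pi\be},\qquad \alpha=\frac2{\sqrt g},\qquad \mu_L=2\sqrt g\log L-\frac34\sqrt g\log\log L .
\]
Then the IV-GFF on $\Lambda_L$ satisfies
\[
\lim_{L\to\infty}\ \sup_{b\in\Z}\ \Big|\,\P\Big(\max_{x\in\Lambda_L}m_x<b\Big)-\E\exp\Big(-c_*Z([0,1]^2)\,e^{-\alpha(b-\mu_L)}\Big)\Big|=0 .
\]
\end{theorem}

In particular $\max m-\mu_L$ is tight, and it converges in law whenever the fractional part of $\mu_L$ converges. Some such restriction is necessary, because the maximum is an integer. The second theorem describes the positions and heights of all near-maximal points.

\begin{theorem}\label{thm-process}
Let $0<\beta<\beta_0$. There is a random locally finite point measure $\mc D$ on $\Z$, whose largest point is $0$, such that the following holds. If $L\to\infty$ and $\mu_L-\lfloor\mu_L\rfloor\to s$, then
\[
\sum_{x\in\Lambda_L}\delta_{(x/L,\ m_x-\lfloor\mu_L\rfloor)}\ \longrightarrow\ \sum_{i}\sum_{d\in\mc D_i}\delta_{(x_i,\ k_i+d)}
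\]
in law, for the vague topology on $[0,1]^2\times(\Z\cup\{+\infty\})$. Here, given $Z$, the points $(x_i,k_i)$ form a Poisson process of intensity $c_*(1-e^{-\alpha})\,Z\otimes\sum_{k\in\Z}e^{-\alpha(k-s)}\delta_k$. The $\mc D_i$ are independent copies of $\mc D$, independent of $Z$ and of these points.
\end{theorem}

\subsection{Discrete Gaussian free field}\label{sec-gff}
The \emph{discrete Gaussian free field} (GFF) is the random element of $\R^\Lambda$ with density proportional to \eqref{eq-law}. Throughout, $\Gamma^\Lambda$ denotes the GFF at inverse temperature $1/(2\pi g)$. The leading order of its maximum is due to Bolthausen, Deuschel and Giacomin \cite{BDG01}, the limit law to Bramson, Ding and Zeitouni \cite{BDZ16}, and the extremal process to Biskup and Louidor \cite{BL16,BL18,BL20}.

We use these results in the following form, which combines \cite[Theorem 1.1]{BL16} with the clustering of near-maxima \cite[Theorem 1.1]{DZ14}. There is a random measure $Z$ such that, for disjoint open squares $S_1,\dots,S_p\subset(0,1)^2$ and uniformly in $u\in\R^p$,
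\begin{equation}\label{eq-BL}
\P\Big(\max_{x\in LS_i}\Gamma^{\Lambda_L}_x<\mu_L+u_i\ \text{ for all } i\Big)\longrightarrow\E\exp\Big(-\sum_iZ(S_i)e^{-\alpha u_i}\Big).
\end{equation}
Almost surely $Z$ is finite, charges every non-empty open set, and gives no mass to a prescribed line. By \cite{BL20} it is the critical Liouville measure of the continuum free field, and \eqref{eq-BL} fixes its normalization.

Theorem~\ref{thm-max} can therefore be restated as follows: the total variation distance between the laws of
\[
\max m^{\Lambda_L}\qquad\text{and}\qquad\big\lfloor\max\Gamma^{\Lambda_L}+\alpha^{-1}\log c_*\big\rfloor
\]
tends to zero.

\subsection{Discussion}
After \cite{W19}, Garban and Sep\'ulveda \cite{GS} improved the upper bound on the maximum of the IV-GFF. Bauerschmidt, Park and Rodriguez \cite{BPR} proved that at high temperature the field scales to a multiple of the continuum free field, and Park \cite{Park} obtained asymptotics for its multi-point functions. The recent preprint \cite{OAI} obtains Gaussian scaling limits throughout the rough phase. Scaling limits do not determine the law of the maximum, which is affected by every scale down to that of the lattice. The maximum at low temperature was analyzed in \cite{LMS16}.

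The work closest to ours is that of Biskup and Huang \cite{BiH}. They proved the counterparts of Theorems~\ref{thm-max} and~\ref{thm-process} for the hierarchical model and left the case of $\Z^2$ open. In their setting the temperature is not renormalized, and the renormalization map acts on functions of one variable. Their result covers all subcritical $\beta$. Ours, like that of \cite{W19}, requires $\beta$ to be small, and we do not treat the rest of the rough phase.

The proof draws on several earlier ideas. We remove charges by complex translations, as in \cite{MS77,FS81}. We organize these translations with the polymer and charge decompositions of \cite{DH00}, after the initial smoothing of \cite{BPR}. The neutral terms are never integrated out, so there is no large-field problem, and the outcome is a single uniformly convex model. The use of singular integrals to bound cumulants of such a model goes back to Conlon and Spencer \cite{CS14}. We then compare the IV-GFF with the GFF by observing both through independent noise, a device related to the Polchinski flow used in \cite{BH22}. Finally, we show that the tail of the maximum nearly solves a heat equation with an absorbing boundary, as in the analysis of the Fisher--KPP equation in \cite{NRR17}. We conclude with a decomposition into coarse and fine fields, as in \cite{BDZ16}.

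Section~\ref{sec-prelim} collects notation and standard facts. Section~\ref{sec-overview} reduces Theorem~\ref{thm-max} to two propositions, which are proved in Sections~\ref{sec-adm} and~\ref{sec-univ}. Theorem~\ref{thm-process} is proved in Section~\ref{sec-process}. The renormalization argument is in the appendix.

\section{Notation and preliminaries}\label{sec-prelim}
\subsection{Conventions}
Distances in $\Z^2$ are measured in the sup norm, and $B^r$ is the set of sites within distance $r$ of $B$. We write $\gamma_v$ for the centered Gaussian density on $\R$ with variance $v$. The letters $c,C$ denote positive constants that may change from line to line. They may depend on $\beta$ unless they are called absolute. Length scales are assumed to be large whenever this is needed.

\subsection{The massive field}
For $t\in[0,1]$ and $v\in\R^\Lambda$, let $\nabla_tv=(\nabla v,\sqrt t\,v)$, a function on edges and sites. Then $\nabla_t^*\nabla_t=-\Delta_\Lambda+t$, where $\Delta_\Lambda$ is the Dirichlet Laplacian, and we write $G_t$ for its inverse. For $f\in\R^\Lambda$, let $\P_{\Lambda,t,f}$ be the law on $\Z^\Lambda$ proportional to
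\[
\exp\Big[-\frac\beta2\|\nabla_tm\|_2^2+\langle f,m\rangle\Big].
\]
We write $\Cum_{\Lambda,t,f}(f_1,\dots,f_4)$ for the joint cumulant of the variables $\langle f_i,m\rangle$ under this law. We write $K^\Lambda_t$ for $\beta$ times the covariance matrix under $\P_{\Lambda,t,0}$. Completing the square gives
\begin{equation}\label{eq-theta}
\log\E_{\Lambda,t,0}\,e^{\langle f,m\rangle}=\frac{\langle f,G_tf\rangle}{2\beta}+\log\frac{\Theta(\beta^{-1}G_tf)}{\Theta(0)},\qquad
\Theta(\psi):=\sum_{m\in\Z^\Lambda}e^{-\frac\beta2\|\nabla_t(m-\psi)\|_2^2}.
\end{equation}
The periodic function $\Theta$ has positive Fourier coefficients, so $\Theta\le\Theta(0)$. Hence the left side of \eqref{eq-theta} is at most $\langle f,G_tf\rangle/(2\beta)$. We call this \emph{Gaussian domination}.

\subsection{Monotonicity}
By Holley's criterion \cite{GHM}, $\P_{\Lambda,t,f}$ is stochastically increasing in $f$. In particular, the covariance of $m_x$ and $m_{x'}$ is non-negative. We also use the sublattice monotonicity of Regev and Stephens-Davidowitz (see \cite{RS17} and \cite[Appendix C]{AHPS}). It states that the moment generating function of a centered Gaussian measure on a lattice decreases when the lattice is replaced by a sublattice. Thus
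\begin{equation}\label{eq-sublattice}
\langle f,K_t^\Lambda f\rangle\le\langle f,K_t^{\Lambda'}f\rangle,\qquad\Lambda\subset\Lambda'.
\end{equation}

\subsection{The Green's function}
On $\Lambda=\{1,\dots,R\}^2$, the eigenfunctions of $-\Delta_\Lambda$ are $e_k(x)=\sin(k_1x_1)\sin(k_2x_2)$, for $k\in\frac\pi{R+1}\Lambda$. The eigenvalues are $\omega(k)=4\sin^2(k_1/2)+4\sin^2(k_2/2)\asymp|k|^2$. We have $\|e_k\|_2\asymp R$ and $\|\nabla_te_k\|_\infty^2\le\omega(k)+t$.

Call $\varrho:\Z^2\to\R$ a \emph{$t$-weight} if its Lipschitz constant is at most $c_0\sqrt t$, where $c_0\le1$ is a small absolute constant. On an edge we use its value at either endpoint. Uniformly in the square $\Lambda$, in $t\in[0,1]$ and in the $t$-weight $\varrho$,
\begin{equation}\label{eq-CZ}
\|\nabla_tG_t\nabla_t^*J\|_p\le C_p\|J\|_p\quad(1<p<\infty),\qquad
\|e^\varrho\nabla_tG_t\nabla_t^*J\|_2\le C\|e^\varrho J\|_2 .
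\end{equation}
The first bound is the Calder\'on--Zygmund inequality. Indeed, on $\Z^2$ and for $t>0$ the operator is a Fourier multiplier that satisfies Mikhlin's condition uniformly in $t$. Its kernel is summable, so the same bound holds for periodic functions. Odd reflection in the sides of $\Lambda$ gives the Dirichlet case, and $t=0$ follows by continuity. For the second bound, test $\nabla_t^*\nabla_tu=\nabla_t^*J$ against $e^{2\varrho}u$ and use $\nabla_t(e^{2\varrho}u)=e^{2\varrho}(\nabla_tu+O(c_0\sqrt t\,|u|))$.

Standard random walk estimates \cite[Chapters 4 and 6]{LL10} give, for $\Lambda$ of side-length $R$,
\begin{equation}\label{eq-green}
\Var\Gamma^\Lambda_x=g\log\dist(x,\Lambda^c)+O(1),\qquad
\Cov(\Gamma^\Lambda_x,\Gamma^\Lambda_{x'})\le g\log\frac R{1+|x-x'|}+C .
\end{equation}
The second bound is sharp up to $O(1)$ if $x,x'$ are at distance at least $R/10$ from $\Lambda^c$. Moreover, $\Var\Gamma_x^\Lambda$ changes by at most $C\log R/\dist(x,\Lambda^c)$ when $x$ moves to a neighbor.

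\subsection{Markov field property}
Let $\Pi_1,\Pi_2,\dots$ be squares in $\Lambda$ at mutual distance at least $2$. Then $\Gamma^\Lambda$ has the law of $\Phi+\sum_i\Gamma^{\Pi_i}$, where the terms are independent and the \emph{binding field} $\Phi$ is centered, Gaussian and harmonic in each $\Pi_i$. If $\Lambda$ has side-length $R$, then $\Var\Phi_x\le C\log R$. So $\max|\Phi|\le\log^2R$ outside an event of probability $e^{-c\log^3R}$. Outside this event, the gradient estimate for harmonic functions gives
\begin{equation}\label{eq-osc}
|\Phi_x-\Phi_{x'}|\le\frac{C\log^2R}{\dist(x,\Pi_i^c)},\qquad x\sim x',\ x\in\Pi_i .
\end{equation}

\section{Proof of Theorem~\ref{thm-max} -- overview}\label{sec-overview}
We show that, up to a small error in total variation, the IV-GFF is obtained from a GFF by a randomized rounding that is local and monotone. The range of this rounding is a power of the side-length strictly smaller than one. We then show that any such rounding affects the law of the maximum through a single constant.

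\begin{definition}\label{def-adm}
Fix $g>0$, and let $\alpha=2/\sqrt g$ and $\delta=10^{-3}$. Let $h=(h^\Lambda)$ be a family of integer-valued random fields indexed by squares, whose laws are compatible with translations. We call $h$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] For $\Lambda$ of side-length $R\ge3$, sites $x,x'\in\Lambda$ and $|\lambda|\le2\alpha$,
\[
\E e^{\lambda h_x^\Lambda}\le(\log R)^CR^{g\lambda^2/2},\qquad
\E e^{\alpha(h^\Lambda_x+h^\Lambda_{x'})}\le(\log R)^CR^8(1+|x-x'|)^{-4}.
\]
\item[(A2)] For every large integer $r$ and every square $B$ there is a Markov kernel $\mathsf Q_B^r$ from $\R^{B^r}$ to $\Z^B$. These kernels are stochastically increasing, compatible with translations, and commute with the addition of integer constants. If $\Lambda$ has side-length at most $r^{1+\delta}$ and $B_1^r,B_2^r,\ldots\subset\Lambda$ are disjoint, then the law of $(h^\Lambda|_{B_i})_i$ is within total variation distance $r^{-\delta}$ of
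\[
\E\bigotimes_i\mathsf Q^r_{B_i}(\Gamma^\Lambda,\cdot).
\]
\end{enumerate}
Families $h^1,\dots,h^p$ on one probability space are \emph{jointly admissible} if each satisfies (A1) and the $\Z^p$-valued field $(h^1,\dots,h^p)$ satisfies (A2).
\end{definition}

For example, \eqref{eq-green} shows that the families $\lfloor\Gamma+\theta_i\rfloor$ are jointly admissible for any real numbers $\theta_i$, with deterministic kernels.

\begin{proposition}\label{prop-adm}
There exists $\beta_0>0$ such that for $0<\beta<\beta_0$ the IV-GFF is admissible with $g=1/(2\pi\be)$, for some $\be\in[\beta,(1+e^{-1/(2\beta)})\beta]$.
\end{proposition}

\begin{proposition}\label{prop-univ}
To every admissible family $h$ one can associate a constant $c(h)\in(0,\infty)$ so that the following holds. Let $h^1,\dots,h^p$ be jointly admissible, and let $S_1,\dots,S_p\subset(0,1)^2$ be disjoint open squares. Then for the fields on $\Lambda_L$, uniformly in $b\in\Z^p$ as $L\to\infty$,
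\[
\P\Big(\max_{x\in LS_i}h^i_x<b_i\ \text{ for all } i\Big)=\E\exp\Big(-\sum_ic(h^i)Z(S_i)e^{-\alpha(b_i-\mu_L)}\Big)+o(1).
\]
\end{proposition}

Theorem~\ref{thm-max} follows by taking $p=1$, $S_1=(0,1)^2$ and $c_*=c(m)$. The assumption that $\beta$ is small enters only through Proposition~\ref{prop-adm}.

\section{Proof of Proposition~\ref{prop-adm}}\label{sec-adm}
\subsection{Renormalization step}
The following theorem represents $\Theta$ as the partition function of a uniformly convex model. It is proved in the appendix. Note that $G_t\ge\frac19$.

\begin{theorem}\label{thm-RG}
There are absolute constants $\beta_1,C_1>0$ such that the following holds. Let $\beta<\beta_1$, let $\Lambda$ be a square and let $t\in(0,1]$. Let $\zeta$ be a centered Gaussian field with covariance $\mathsf C=\beta^{-1}(G_t-\frac1{10})$. There is a smooth function $\mc U:\R^\Lambda\times\R^\Lambda\to\R$, bounded with all its derivatives, such that
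\[
\Theta(\psi)=\mathrm{const}\cdot\E\,e^{\mc U(\zeta,\psi)},\qquad\psi\in\R^\Lambda .
\]
At every point, its derivatives in directions $z_i\in\R^\Lambda\times\R^\Lambda$ satisfy:
\begin{enumerate}
\item $|\mc U^{(q)}[z_1,\dots,z_q]|\le C_1e^{-1/\beta}\prod_i\|\nabla_tz_i\|_{p_i}$ whenever $2\le q\le4$ and $\sum_i1/p_i=1$;
\item $|\mc U''[z_1,z_2]|\le C_1e^{-1/\beta}\|e^\varrho\nabla_tz_1\|_2\|e^{-\varrho}\nabla_tz_2\|_2$ for every $t$-weight $\varrho$.
\end{enumerate}
\end{theorem}

We use it only through the next proposition.

\begin{proposition}\label{prop-cum}
For $\beta$ small enough, the following hold for all squares $\Lambda$, all $t\in(0,1]$ and all $f\in\R^\Lambda$:
\begin{enumerate}[(a)]
\item $(1+e^{-1/(2\beta)})^{-1}G_t\le K_t^\Lambda\le G_t$;
\item $0\le\Cov_{\Lambda,t,f}(m_x,m_{x'})\le Ct^{-1}e^{-c\sqrt t|x-x'|}$;
\item $|\Cum_{\Lambda,t,f}(f_1,\dots,f_4)|\le C\prod_i\|\nabla_tG_tf_i\|_4$.
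\end{enumerate}
By continuity, (a) and (c) also hold for $t=0$.
\end{proposition}

\begin{proof}
Let $V=\log\Theta$ and $\epsilon=e^{-1/\beta}$. We claim that at every point, with $C$ absolute,
\begin{equation}\label{eq-V}
|V''[v_1,v_2]|\le C\epsilon\|e^\varrho\nabla_tv_1\|_2\|e^{-\varrho}\nabla_tv_2\|_2,\qquad
|V^{(4)}[v_1,\dots,v_4]|\le C\epsilon\prod_i\|\nabla_tv_i\|_4 .
\end{equation}
Granting this, (a) and (c) follow by differentiating \eqref{eq-theta}, together with Gaussian domination. For (b), take $\varrho=c_0\sqrt t\,|\cdot-x|$. Since $\delta_x=\nabla_t^*(0,t^{-1/2}\delta_x)$, \eqref{eq-CZ} gives
\[
\|e^{\varrho}\nabla_tG_t\delta_x\|_2\,\|e^{-\varrho}\nabla_tG_t\delta_{x'}\|_2\le Ct^{-1}e^{-c_0\sqrt t|x-x'|}.
\]
This bounds both $G_t(x,x')=\langle\nabla_tG_t\delta_x,\nabla_tG_t\delta_{x'}\rangle$ and $V''[G_t\delta_x,G_t\delta_{x'}]$.

To prove \eqref{eq-V}, consider the Langevin dynamics
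\[
d\zeta_u=\big(-\zeta_u+\mathsf C\,\partial_\zeta\mc U(\zeta_u,\psi)\big)du+\sqrt{2\mathsf C}\,dB_u,\qquad\zeta_0=0,
\]
driven by the same Brownian motion for all $\psi$. If $\langle f,v\rangle\le\|\nabla_tv\|_{p'}$ for all $v$, where $p'$ is conjugate to $p$, then $f=\nabla_t^*J$ with $\|J\|_p\le1$, by Hahn--Banach. Hence \eqref{eq-CZ} gives
\begin{equation}\label{eq-dual}
\|\nabla_t\mathsf Cf\|_p\le C_p\,\beta^{-1}\sup\{\langle f,v\rangle:\|\nabla_tv\|_{p'}\le1\},
\end{equation}
and likewise for the weighted norms. Since $\epsilon/\beta$ is small, the dynamics contracts the norm $\|\nabla_t\cdot\|_2$. It therefore converges to its invariant law, which is the law of $\zeta$ tilted by $e^{\mc U(\zeta,\psi)}$. With $z_u=(\zeta_u,\psi)$, this gives
\begin{equation}\label{eq-Vprime}
V'(\psi)[v]=\lim_{u\to\infty}\E\,\mc U'(z_u)[(0,v)].
\end{equation}

For non-empty $I\subset\{1,2,3\}$, let $z_u^I$ and $\zeta_u^I$ be the derivatives with respect to $\psi$ in the directions $(v_i)_{i\in I}$. Then
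\[
\zeta_u^I=\int_0^ue^{-(u-u')}\,\mathsf C\sum_{\{I_1,\dots,I_q\}}\mc U^{(q+1)}(z_{u'})\big[(\cdot,0),z_{u'}^{I_1},\dots,z_{u'}^{I_q}\big]\,du',
\]
where the sum is over partitions of $I$. Apply \eqref{eq-dual} with $p=4/|I|$, and property 1. The term with $q=1$ is at most $C\epsilon\beta^{-1}\sup_{u'\le u}\|\nabla_tz_{u'}^I\|_p$, and can be absorbed on the left. Induction on $|I|$ gives
\[
\sup_u\|\nabla_tz_u^I\|_{4/|I|}\le C\prod_{i\in I}\|\nabla_tv_i\|_4 .
\]
In the same way, property 2 gives $\sup_u\|e^\varrho\nabla_tz_u^{\{1\}}\|_2\le C\|e^\varrho\nabla_tv_1\|_2$. By the chain rule, the first and third derivatives of $\E\,\mc U'(z_u)[(0,v)]$ satisfy the bounds in \eqref{eq-V}, uniformly in $u$ and $\psi$. Viewed as bounds on finite differences, they pass to the limit \eqref{eq-Vprime}.
\end{proof}

The left side of \eqref{eq-theta} is even in $f$. So Taylor's theorem and (c) give
\begin{equation}\label{eq-Taylor}
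\Big|\log\E_{\Lambda,t,0}\,e^{\langle f,m\rangle}-\frac1{2\beta}\langle f,K_t^\Lambda f\rangle\Big|\le C\|\nabla_tG_tf\|_4^4,\qquad t\in[0,1].
\end{equation}

\subsection{Locality}
Let $f,f'\in\R^\Lambda$, $B\subset\Lambda$ and $t\in(0,1]$. Couple each of $\P_{\Lambda,t,f}$ and $\P_{\Lambda,t,f'}$ monotonically with $\P_{\Lambda,t,f\vee f'}$. The fields are integer-valued, so the probability of a disagreement at $x$ is at most the difference of the means at $x$. By Proposition~\ref{prop-cum}(b), the marginals on $B$ therefore satisfy
\begin{equation}\label{eq-mixing}
d_{\mathrm{TV}}\big(\P_{\Lambda,t,f}|_B,\P_{\Lambda,t,f'}|_B\big)\le Ct^{-1}\sum_{x\in B}\sum_{x'\in\Lambda}e^{-c\sqrt t|x-x'|}\,|f_{x'}-f'_{x'}| .
\end{equation}

Now let $\Lambda\subset\Lambda'$. Under $\P_{\Lambda',t,0}$, given the field outside $\Lambda$, the field in $\Lambda$ has law $\P_{\Lambda,t,f}$ for an $f$ supported on the sites adjacent to $\Lambda^c$. By Gaussian domination, $\E|f_x|\le Ct^{-1/2}$ and $\E m_x^4\le Ct^{-2}$. Hence \eqref{eq-mixing} and the Cauchy--Schwarz inequality give
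\[
|K_t^\Lambda(x,x')-K_t^{\Lambda'}(x,x')|\le Ct^{-C}e^{-c\sqrt t\dist(\{x,x'\},\Lambda^c)}.
\]
So $K_t^\Lambda(x,x')$ has a limit $K_t(x-x')\ge0$ as $\Lambda\uparrow\Z^2$, which has the symmetries of the lattice. Using (b) once more,
\begin{equation}\label{eq-local}
|K_t^\Lambda(x,x')-K_t(x-x')|\le Ct^{-C}e^{-c\sqrt t\,(|x-x'|+\dist(x',\Lambda^c))}.
\end{equation}

\subsection{The effective temperature}
Let $\Lambda$ have side-length $R$. Differentiating the covariance in $t$ gives
\begin{equation}\label{eq-flow}
\partial_tK_t^\Lambda=-(K_t^\Lambda)^2-E_t,\qquad
\langle f,E_tf'\rangle=\frac{\beta^2}2\sum_{x\in\Lambda}\Cum_{\Lambda,t,0}(f,f',\delta_x,\delta_x).
\end{equation}
The last sum equals $\E\Cum_{\Lambda,t,0}(f,f',N,N)$, where $N$ is a field of independent standard Gaussians. Each coordinate of $\nabla_tG_tN$ has variance at most $CR^{-2}\sum_k(\omega(k)+t)^{-1}\le C\log(2/t)$. Hence Proposition~\ref{prop-cum}(c) gives
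\begin{equation}\label{eq-E}
|\langle f,E_tf'\rangle|\le CR\log(2/t)\,\|\nabla_tG_tf\|_4\|\nabla_tG_tf'\|_4 .
\end{equation}
Let $P_t(k)=1/\hat K_t(k)$, where $\hat K_t(k)=\sum_xK_t(x)e^{ik\cdot x}$.

\begin{lemma}\label{lm-sigma}
There exists $\sigma\in[1,1+e^{-1/(2\beta)}]$ such that for $t\in(0,1]$ and $k\in[-\pi,\pi]^2$,
\[
|P_t(k)-t-\sigma\omega(k)|\le C(t^{15/8}+|k|^{5/2}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq-local} and symmetry, $\|K_t^\Lambda e_k-\hat K_t(k)e_k\|_2=o(R)$ as $R\to\infty$, for fixed $t>0$ and uniformly in $k$. So Proposition~\ref{prop-cum}(a) shows that $P_t/(\omega+t)\in[1,1+e^{-1/(2\beta)}]$. Test \eqref{eq-flow} against $e_k/\|e_k\|_2$. By \eqref{eq-E}, the term $E_t$ contributes at most $C\log(2/t)/(\omega+t)$. Integrating over an interval of values of $t$ and letting $R\to\infty$, we find that $P_t(k)$ is locally Lipschitz in $t$, with $|\partial_tP_t-1|\le C(\omega+t)\log(2/t)$. Therefore
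\begin{equation}\label{eq-Pst}
|(P_s(k)-s)-(P_t(k)-t)|\le Cs^{15/8},\qquad t\le s,\quad|k|\le s^{3/4}.
\end{equation}
Taking $k=0$ and $t\downarrow0$ gives $P_s(0)=s+O(s^{15/8})$.

We have $K_s\ge0$ and $\sum_xK_s(x)\le1/s$. Together with the exponential decay of $K_s$, this gives $\sum_xK_s(x)|x|^q\le Cs^{-1}(s^{-1/2}\log(2/s))^q$ for $q=2,4$. A Taylor expansion, using the lattice symmetries, then yields a number $\sigma_s$ such that for small $s$,
\[
P_s(k)=s+\sigma_s\omega(k)+O(s^{15/8}),\qquad|k|\le s^{3/4}.
\]
Inserting this in \eqref{eq-Pst} with $|k|=(s/2)^{3/4}$ gives $|\sigma_s-\sigma_t|\le Cs^{3/8}$ for $t\in[s/2,s]$. So $\sigma_s=\sigma+O(s^{3/8})$ for some $\sigma$. If $s:=\max(t,|k|^{4/3})$ is small, the claimed bound follows from the last two displays. Otherwise it is trivial. The range of $\sigma$ follows from that of $P_t/(\omega+t)$.
\end{proof}

We define $\be=\sigma\beta$. The next lemma shows that the same constant governs the field in a square.

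\begin{lemma}\label{lm-homog}
For $0\le t\le R^{-9/5}$, the operator $T=K_t^\Lambda-(-\sigma\Delta_\Lambda+t)^{-1}$ has norm at most $CR^{2-1/40}$ on $\ell^2(\Lambda)$.
\end{lemma}

\begin{proof}
Both terms of $T$ lie between $0$ and $G_t$, so $\|Tf\|_2\le CR\langle f,G_tf\rangle^{1/2}$. This proves the bound on the span of the $e_k$ with $|k|>R^{-39/40}$. There are $O(R^{1/20})$ remaining values of $k$, so it suffices to prove $\|Te_k\|_2\le CR^{2-1/20}\|e_k\|_2$ for each of them.

Let $w=R^{9/10}$ and $s=R^{-3/2}$. Let $v=\chi e_k$, where $\chi$ is a cutoff that is smooth on scale $w$, vanishes within distance $w$ of $\Lambda^c$, and equals $1$ beyond distance $2w$. Since $|k|\le1/w$, the differences of $v$ of order $q\le3$ are $O(w^{-q})$. Set
\[
f_u=(-\sigma\Delta_\Lambda+u)v,\qquad\varepsilon_u=K_u^\Lambda f_u-v .
\]
Since $\sqrt s\,w=R^{3/20}$, \eqref{eq-local} allows us to replace $K_s^\Lambda$ by $K_s$ in $\varepsilon_s$, with an error smaller than every power of $R$. Plancherel's theorem and Lemma~\ref{lm-sigma} then give
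\[
s\|\varepsilon_s\|_2\le CR\,(s^{15/8}+w^{-5/2})\le CR^{-5/4}.
\]
By \eqref{eq-flow}, $\partial_u\varepsilon_u=-K_u^\Lambda\varepsilon_u-E_uf_u$. Also $K_u^\Lambda\le(u+\omega_0)^{-1}$, where $\omega_0\asymp R^{-2}$ is the lowest eigenvalue. Hence
\[
(t+\omega_0)\|\varepsilon_t\|_2\le(s+\omega_0)\|\varepsilon_s\|_2+\int_t^s(u+\omega_0)\|E_uf_u\|_2\,du .
\]
For $u\le s$, \eqref{eq-CZ} gives $\|\nabla_uG_uf_u\|_4\le C\|\nabla_uv\|_4\le C\sqrt{Rs}$. For any $f$ we have $\|\nabla_uG_uf\|_4\le\|\nabla_uG_uf\|_2\le u^{-1/2}\|f\|_2$. So by \eqref{eq-E} the integral is at most $CR^{3/2}s^2\log R\le CR^{-5/4}$. We conclude that $\|\varepsilon_t\|_2\le CR^{3/4}$.

It remains to treat $v'=e_k-v$. It is supported on $O(Rw)$ sites, and $|\nabla_tv'|\le C|k|$ because $|e_k|\le C|k|w$ on these sites and $\sqrt t\le1/w$. Thus
\[
\|K_t^\Lambda(-\sigma\Delta_\Lambda+t)v'-v'\|_2\le CR\|\nabla_tv'\|_2\le C|k|R^{2-1/20}.
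\]
Altogether $(\sigma\omega(k)+t)\|Te_k\|_2\le C(R^{3/4}+|k|R^{2-1/20})$. This suffices, since $|k|\ge c/R$.
\end{proof}

\subsection{Proof of (A1)}
Let $f=\lambda\delta_x+\lambda'\delta_{x'}$ with $|\lambda|,|\lambda'|\le2\alpha$. The gradient of the potential kernel of $\Z^2$ is in $\ell^4$, so $\|\nabla G_0f\|_4\le C$ by \eqref{eq-CZ}. By \eqref{eq-Taylor} it is enough to bound $\langle f,K_0^\Lambda f\rangle$.

Let $t=R^{-2}/\log R$. For $u\le t$ we have $\|K_u^\Lambda f\|_2^2\le CR^2\log R$, and \eqref{eq-E} gives $|\langle f,E_uf\rangle|\le CR\log(2/u)\log R$. So by \eqref{eq-flow} and \eqref{eq-sublattice},
\[
\langle f,K_0^\Lambda f\rangle\le\langle f,K_t^\Lambda f\rangle+C\le\langle f,K_t*f\rangle+C .
\]
By Lemma~\ref{lm-sigma}, $\hat K_t-(\sigma\omega+t)^{-1}$ is bounded in $L^1([-\pi,\pi]^2)$, uniformly in $t$. Hence $K_t$ is within $O(1)$ of the Green's function of $-\sigma\Delta+t$ on $\Z^2$. That is,
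\[
\beta^{-1}K_t(x)=g\log\frac{t^{-1/2}}{1+|x|}+O(1),\qquad|x|\le R .
\]
Since $t^{-1/2}=R\sqrt{\log R}$ and $g\alpha^2=4$, this proves (A1).

\subsection{Proof of (A2)}
As above, $N$ denotes an independent field of independent standard Gaussians.

\begin{lemma}\label{lm-noise}
Let $\Lambda$ have side-length $R$ and let $0<s\le R^{-2+1/200}$. Then the laws of $\phi=m^\Lambda+(\beta s)^{-1/2}N$ and $\bar\phi=\Gamma^\Lambda+(\beta s)^{-1/2}N$ are within total variation distance $CR^{-1/200}$.
\end{lemma}

\begin{proof}
The density of $\phi$ at $\psi$ is proportional to $e^{-\beta s\|\psi\|_2^2/2}\,\E_{\Lambda,s,0}\,e^{\beta s\langle\psi,m\rangle}$. The same formula holds for $\bar\phi$, with $m$ replaced by a Gaussian field of covariance $\beta^{-1}(-\sigma\Delta_\Lambda+s)^{-1}$. By \eqref{eq-Taylor}, the logarithm of the ratio of the two densities is a constant plus
\[
X(\psi)=\tfrac12\beta s^2\langle\psi,T\psi\rangle+O\big(\|s\nabla_sG_s\psi\|_4^4\big),
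\]
where $T$ is as in Lemma~\ref{lm-homog}, with $t=s$. The sum of the two relative entropies equals $\E X(\phi)-\E X(\bar\phi)$.

In the quadratic term the contributions of the noise cancel. What remains is at most
\[
Cs^2\|T\|\,\E\big(\|m\|_2^2+\|\Gamma\|_2^2\big)\le Cs^2R^{4-1/40}\log R\le CR^{-3/200}\log R .
\]
By Gaussian domination, both $sG_s\phi$ and $sG_s\bar\phi$ are sub-Gaussian with variance proxy $\beta^{-1}sG_sG_0$. After applying $\nabla_s$, each coordinate has variance proxy at most $CR^{-2}\sum_ks/\omega(k)\le Cs\log R$. So the quartic term contributes at most $CR^2s^2\log^2R\le CR^{-1}$. Pinsker's inequality completes the proof.
\end{proof}

Given $r$, let $s=r^{-2+\delta}$. We define $\mathsf Q_B^r(\psi,\cdot)$ in two steps. First set $\phi=\psi+(\beta s)^{-1/2}N$ on $B^r$. Then sample a field from $\P_{B^{r-1},s,f}$, where
\begin{equation}\label{eq-kernel}
f_x=\beta s\phi_x+\beta\sum_{x'\sim x,\ x'\notin B^{r-1}}\phi_{x'},
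\end{equation}
and restrict it to $B$. In words, the second step samples the IV-GFF with boundary values $\phi$ and with the additional weight $\exp(-\frac{\beta s}2\sum_x(m_x-\phi_x)^2)$. This kernel is increasing, compatible with translations, and commutes with integer shifts.

Let $\Lambda$ and the $B_i$ be as in (A2), and let $\phi=m^\Lambda+(\beta s)^{-1/2}N$. Given $\phi$, the law of $m^\Lambda$ is $\P_{\Lambda,s,\beta s\phi}$. Condition also on $m^\Lambda$ outside $\bigcup_iB_i^{r-1}$. Then the restrictions to the $B_i^{r-1}$ are independent, with laws given by \eqref{eq-kernel} with $m_{x'}$ in place of $\phi_{x'}$. We have $\E|m_{x'}-\phi_{x'}|\le Cr$ and $\sqrt s\,r=r^{\delta/2}$. So by \eqref{eq-mixing}, replacing $m_{x'}$ by $\phi_{x'}$ changes the joint law on the $B_i$ by at most $r^Ce^{-cr^{\delta/2}}$.

After this replacement, the fields are produced from $\phi$ by the second step of the kernels. The side-length of $\Lambda$ satisfies $r\le R\le r^{1+\delta}$, so $s\le R^{-2+1/200}$. By Lemma~\ref{lm-noise}, we may replace $\phi$ by $\bar\phi$ at a cost of $Cr^{-1/200}$. The result is exactly the law in (A2). This proves Proposition~\ref{prop-adm}.\qed

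\section{Proof of Proposition~\ref{prop-univ}}\label{sec-univ}
Fix an admissible family $h$, on which constants may now depend. Let
\[
\pi_B^r(\psi)=\mathsf Q_B^r\big(\psi,\{\text{the maximum over $B$ is at least } 0\}\big).
\]
This function is increasing in $\psi$. For an integer $b$, the probability under $\mathsf Q^r_B(\psi,\cdot)$ that the maximum is at least $b$ equals $\pi_B^r(\psi-b)$.

\subsection{The maximum in one cell}
For a large integer $j$, let
\[
\ell=2^j,\qquad\kappa=\kappa_j=(\log j)^3,\qquad D_j=(\log j)^4,\qquad r=\lfloor\ell e^{-\kappa}\rfloor,\qquad\tau_j=\log\ell+4\kappa .
\]
Note that $e^{-\kappa}$ is smaller than every power of $j$, but much larger than $r^{-\delta}$. A \emph{cell} is a square $B$ of side-length $\ell$. Let $x_B$ be its lower left corner, let $B^+=B^{\lceil\ell e^\kappa\rceil}$, and let $v_j=\Var\Gamma^{B^+}_{x_B}=g(\log\ell+\kappa)+O(1)$. For $u,y\in\R$ and $\tau>v_j/g$, define
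\begin{align*}
q_j(u)&=\min\Big\{\E\pi_B^r(\Gamma^{B^+}-u),\ \P\Big(\max_Bh^{B^+}\ge\lfloor u\rfloor\Big)\Big\},\\
W_j(\tau,y)&=\ell^{-2}e^{2\tau+\alpha y}\,(\gamma_{g\tau-v_j}*q_j)(2\sqrt g\,\tau+y).
\end{align*}
The function $q_j$ is non-increasing, and by (A2) it is within $r^{-\delta}$ of the first entry of the minimum. Since $e^{2s+\alpha y}\gamma_{gs}(2\sqrt g\,s+y)=\gamma_{gs}(y)$, the function $W_j$ solves the heat equation:
\begin{equation}\label{eq-heat}
W_j(\tau+s,\cdot)=\gamma_{gs}*W_j(\tau,\cdot).
\end{equation}
By (A1), $q_j(u)\le\ell^2j^Ce^{\lambda^2v_j/2-\lambda u}$ for $\lambda\in[0,2\alpha]$. Taking $\lambda=\alpha\pm j^{-1/2}$, or else using $q_j\le1$, we get
\begin{equation}\label{eq-crude}
W_j(\tau,y)\le\min\big\{j^Ce^{-|y|/\sqrt j},\ e^{\alpha y+20\kappa}\big\},\qquad\tau\le\log\ell+10\kappa .
\end{equation}

\begin{lemma}\label{lm-cell}
Let $\Lambda$ have side-length at most $\ell e^{8\kappa}$, and let $B$ be a cell with $\dist(B,\Lambda^c)\ge\ell e^{2\kappa}$. Let $g\tau=\Var\Gamma^\Lambda_x$ for some $x\in B^{2\ell}$, and let $u=2\sqrt g\,\tau+y$. If $|\psi+u|\le e^{-\kappa}$ on $B^r$, then
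\[
\E\pi_B^r(\Gamma^\Lambda+\psi)=(1+O(e^{-\kappa/2}))\,\ell^2e^{-2\tau-\alpha y}\,W_j(\tau,y)+O(r^{-\delta}).
\]
If $u$ is an integer, the same formula holds for $\P(\max_Bh^\Lambda\ge u)$.
\end{lemma}

\begin{proof}
Write $\Gamma^\Lambda=\Phi+\Gamma^{B^+}$. By \eqref{eq-osc}, outside an event of probability $o(r^{-\delta})$, the field $\Phi$ oscillates by at most $Cj^2e^{-\kappa}$ on $B^r$. Moreover $v:=\Var\Phi_{x_B}=g\tau-v_j+O(e^{-\kappa})\asymp\kappa$. By monotonicity, the expectation lies between the two numbers $(\gamma_v*q_j)(u\pm Cj^2e^{-\kappa})$, up to $O(r^{-\delta})$. On $[-j,j]$, the densities $\gamma_v(\cdot\pm Cj^2e^{-\kappa})$ and $\gamma_{g\tau-v_j}$ agree up to a factor $1+O(j^3e^{-\kappa})$. Outside this interval they have mass $o(r^{-\delta})$. The last assertion follows from (A2).
\end{proof}

\subsection{Doubling the cell}
Let $T_j=g\tau_j$, so that $T_{j+1}-T_j\to g\log2$. Define $w_j=W_j(\tau_j,\cdot)$, and define $\rho_j$ by
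\begin{equation}\label{eq-rec}
w_{j+1}=\gamma_{T_{j+1}-T_j}*w_j-\rho_j .
\end{equation}
The next lemma says that $\rho_j$ acts as an absorption term near the origin.

\begin{lemma}\label{lm-rec}
Let $\eta_j(y)=C\exp(-c\kappa_j-c|y|/\sqrt j)$, for suitable $c,C$. For all $j$ beyond some $j_0$,
\[
\rho_j\ge-\eta_j\ \text{ on }\R,\qquad|\rho_j|\le\eta_j\ \text{ on }\{|y|\ge D_j\},\qquad w_j\le\eta_j\ \text{ on }\{y\le-D_j\}.
\]
\end{lemma}

\begin{proof}
It suffices to prove these bounds with $e^{-c\kappa}$ in place of $\eta_j$, and then to take a geometric mean with the first bound in \eqref{eq-crude}. For $y\le-D_j$ they follow from the second bound in \eqref{eq-crude}.

Let $B'$ be a square of side-length $2\ell$, split into cells $B_1,\dots,B_4$. Let $\Lambda=(B')^{\lceil\ell e^{3\kappa}\rceil}$ and $g\tau=\Var\Gamma^\Lambda_{x_{B'}}$, so that $\tau=\log\ell+3\kappa+O(1)$. Let $\mathbb L=\Z-2\sqrt g\,\tau$. For $y\in\mathbb L$, let $A_i=\{\max_{B_i}h^\Lambda\ge2\sqrt g\,\tau+y\}$. Suppose two of these events occur. Then the level is reached either at one of the $O(\ell r)$ sites within distance $r$ of the sides of the cells, or at two sites at distance at least $r$. By (A1),
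\[
0\le\sum_i\P(A_i)-\P\Big(\bigcup_iA_i\Big)\le\ell^2e^{-2\tau-\alpha y}\big(j^Ce^{-\kappa}+e^{C\kappa-\alpha y}\big).
\]
Apply Lemma~\ref{lm-cell} to the $B_i$ with index $j$, and to $B'$ with index $j+1$. For $|y|\le j^{2/3}$ its additive errors are negligible, and for $|y|>j^{2/3}$ we use \eqref{eq-crude} instead. We find that, for $y\in\mathbb L$, the difference $W_j(\tau,y)-W_{j+1}(\tau,y)$ is at least $-e^{-c\kappa}$, and is at most $e^{-c\kappa}$ if $y\ge D_j/2$.

It remains to pass from $\mathbb L$ to $\R$. By Poisson summation, for $v,v'\ge c\kappa$,
\[
\sum_{y'\in\mathbb L}\gamma_v(y-y')\gamma_{v'}(y'-x)=(1+O(e^{-c\kappa}))\,\gamma_{v+v'}(y-x).
\]
Take $v=g(\tau_{j+1}-\tau)\asymp\kappa$ and $v'=g\kappa$, and integrate against $W_j(\tau-\kappa,x)$ and $W_{j+1}(\tau-\kappa,x)$. By \eqref{eq-heat} and \eqref{eq-crude}, for every real $y$,
\[
\rho_j(y)=\sum_{y'\in\mathbb L}\gamma_v(y-y')\big(W_j(\tau,y')-W_{j+1}(\tau,y')\big)+O(e^{-c\kappa}).
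\]
This gives the lower bound. If $y\ge D_j$, the terms with $y'<D_j/2$ contribute at most $j^Ce^{-cD_j^2/\kappa}$, which gives the upper bound.
\end{proof}

\subsection{Tail asymptotics}
\begin{proposition}\label{prop-tail}
There exists $\mathfrak m\in(0,\infty)$ such that
\begin{equation}\label{eq-moment}
\Big|\mathfrak m-\int yw_j(y)\,dy\Big|\le Cj^{-1/3}.
\end{equation}
Let $\mathfrak c(h)=\sqrt{2/\pi}\,g^{-3/2}\mathfrak m$. Uniformly in $\tau\in[\tau_j,\tau_j+3\kappa]$, as $j\to\infty$,
\begin{align}
W_j(\tau,y)&\le CD_j(D_j+|y|)\,j^{-3/2},&&y\in\R,\label{eq-upper}\\
W_j(\tau,y)&=(\mathfrak c(h)+o(1))\,y\,\tau^{-3/2},&&j^{1/50}\le y\le j^{1/3}.\label{eq-asymp}
\end{align}
\end{proposition}

We first prove everything except the strict positivity of $\mathfrak m$. Let $\mathsf p_T(x,y)=\gamma_T(y-x)-\gamma_T(y+x)$. For $x,y>0$ this is the kernel of Brownian motion killed at $0$. For all real $x,y$ it satisfies
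\begin{equation}\label{eq-p}
|\mathsf p_T(x,y)|\le C|x|\min\{|y|T^{-3/2},T^{-1}\}.
\end{equation}

\emph{The upper bound.} Fix $J$. For $j_0\le j<J$, Lemma~\ref{lm-rec} gives
\[
w_{j+1}\le\one_{(-D_J,\infty)}\cdot(\gamma_{T_{j+1}-T_j}*w_j)+\eta_j+\eta_{j+1}.
\]
When we iterate this, an error made at step $j$ is propagated by the kernel of a Brownian motion that must exceed $-D_J$ at the times $T_{j+1},\dots,T_J$. Given such values, the path stays above $-2D_J$ on $[T_{j+1},T_J]$ with probability at least $1-Je^{-cD_J^2}\ge\frac12$. So by \eqref{eq-p} this kernel is at most $C(D_J+|x|)(D_J+|y|)(J-j)^{-3/2}$. The initial term $w_{j_0}$ has a finite first moment, and $\int(1+|x|)\eta_j(x)\,dx\le Cj^{-10}$. Summing over $j$ proves \eqref{eq-upper} for $\tau=\tau_J$. The other values of $\tau$ follow from \eqref{eq-heat}.

\emph{The first moment.} We use \eqref{eq-upper} and \eqref{eq-rec} for $|x|\le D_j$, and Lemma~\ref{lm-rec} elsewhere, to get
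\begin{equation}\label{eq-loss}
\int|x\rho_j(x)|\,dx\le CD_j^4j^{-3/2}.
\end{equation}
Convolution with a centered Gaussian preserves the first moment, so \eqref{eq-moment} follows. The contribution of $y<0$ to $\int yw_j$ tends to zero by the same bounds. Hence $\mathfrak m=\lim_j\int y_+w_j\ge0$.

\emph{The asymptotics.} Let $J^{1/100}\le y\le J^{2/5}$. Iterating \eqref{eq-rec} and taking odd parts gives
\[
w_J(y)=\int\mathsf p_{T_J-T_{j_0}}(x,y)w_{j_0}(x)\,dx-\sum_{j=j_0}^{J-2}\int\mathsf p_{T_J-T_{j+1}}(x,y)\rho_j(x)\,dx+O(e^{-c\kappa_J}),
\]
where the error accounts for $w_J(-y)$ and $\rho_{J-1}(\pm y)$. By \eqref{eq-p} and \eqref{eq-loss}, the terms with $j\ge J/2$ add up to $O(D_J^4J^{-3/2}\log J)=o(yJ^{-3/2})$. For $j<J/2$, the ratio $\mathsf p_{T_J-T_{j+1}}(x,y)/(yT_J^{-3/2})$ is bounded by $C|x|$. For fixed $j$ and $x$ it tends to $\sqrt{2/\pi}\,x$, uniformly in $y$. By dominated convergence, $w_J(y)=(\sqrt{2/\pi}\,\mathfrak m+o(1))\,yT_J^{-3/2}$. Now \eqref{eq-heat} and \eqref{eq-crude} give \eqref{eq-asymp}.

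For later use, note that so far (A1) was applied only with $\lambda\ge0$. The constants in \eqref{eq-crude} and \eqref{eq-moment} depend only on $g$, on the constant in that part of (A1), and on the threshold for $r$ in (A2).

\subsection{Positivity of the constant}
The errors in Lemma~\ref{lm-rec} are of size $\exp(-c(\log j)^3)$. To show that $\mathfrak m>0$ we need a rough lower bound which exceeds them. The \emph{core} $Q^\flat$ of a square $Q$ of side-length $R$ is the square of side-length $\lfloor R/\log^4R\rfloor$ at its center, with a fixed rule for rounding. Let $X_R=\max_{Q^\flat}h^Q$.

\begin{lemma}\label{lm-apriori}
There are arbitrarily large $R$ for which, if $b=2\sqrt g\log R+y$ is an integer with $|y-(\log R)^{1/3}|\le1$, then $\P(X_R\ge b)\ge\exp(-\alpha y-C(\log\log R)^2)$.
\end{lemma}

\begin{proof}
We use the following facts from \cite[Theorem 1.2 and Lemma 2.2]{DRZ17}. Suppose a centered Gaussian field on $\{1,\dots,A\}^2$ has covariance $g\log\frac A{1+|i-i'|}+O(1)$. Then its maximum has mean $\mu_A+O(1)$, and exceeds $\mu_A+u$ with probability at least $ce^{-\alpha u}$ for $0\le u\le\sqrt{g\log A}$.

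Given $R$, let $R'=\lceil R^{1+\delta/2}\rceil$. In this proof only, let $r=\lfloor R/\log^4R\rfloor$. Let $Q$ have side-length $R'$. In the middle half of $Q^\flat$, place an $A\times A$ array of squares $Q_i$ of side-length $R$, with spacing $R+1$ and $A\asymp R'/(R\log^4R)$. Let $x_i$ be a central site of $Q_i$. Write
\[
\Gamma^Q=\Phi'+\Gamma^{Q^\flat},\qquad\Gamma^{Q^\flat}=\Phi+\sum_i\Gamma^{Q_i}.
\]
By \eqref{eq-green}, the facts above apply to $(\Phi_{x_i})_i$. Let $I$ be the index of its maximum, and let $S=\lfloor\Phi_{x_I}+\Phi'_{x_I}\rfloor-1$. By \eqref{eq-osc}, $\Phi+\Phi'\ge S$ on $(Q_I^\flat)^r$ outside an event of probability $r^{-\delta}$. Apply (A2) in $Q$ to the squares $Q_i^\flat$, keep only the square with index $I$, and then apply (A2) in $Q_I$. This gives
\begin{equation}\label{eq-super}
\P(X_{R'}\ge b)\ge\P(X_R+S\ge b)-3r^{-\delta},\qquad b\in\Z,
\end{equation}
where $X_R$ and $S$ are independent.

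Sum \eqref{eq-super} over $|b|\le\log^2R$. The remaining values of $b$ contribute $o(1)$ to the expectations, by (A1) and Gaussian tail bounds. Given $\Phi$, the variable $\Phi'_{x_I}$ is symmetric. We obtain
\[
\E X_{R'}\ge\E X_R+\mu_A-C\ge\E X_R+2\sqrt g\log(R'/R)-C\log\log R .
\]
Iterate the map $R\mapsto R'$ from a fixed large value. It takes $O(\log\log R)$ steps to reach $R$, so $\E X_R\ge2\sqrt g\log R-C(\log\log R)^2$ along this sequence.

By (A1), $\E X_R^2\le C\log^2R$. So Cantelli's inequality gives $\P(X_R\ge\E X_R-1)\ge c/\log^2R$. Also $\P(S\ge\mu_A+u-2)\ge ce^{-\alpha u}$ in the above range of $u$. Inserting these bounds in \eqref{eq-super}, with $u=y+C(\log\log R)^2$, proves the lemma for $R'$.
\end{proof}

Take $R,b,y$ as in the lemma, and choose $j$ with $\tau_j-\log R\in[C',C'+1]$, where $C'$ is a large constant. The core is covered by at most $R^2/\ell^2$ cells. So one of them reaches level $b$ with probability at least $\ell^2R^{-2}e^{-\alpha y-C\log^2j}$. By Lemma~\ref{lm-cell}, $W_j(\tau,y')\ge e^{-C\log^2j}$ for some $\tau\in[\tau_j-C,\tau_j-1]$ and some $y'=y+O(1)$. Since $e^{-\alpha y}W_j(\tau,y)$ is non-increasing in $y$, a bound of the same form holds on $[y'-1,y']$. By \eqref{eq-heat}, for infinitely many $j$,
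\begin{equation}\label{eq-seed}
\int_{j^{1/4}}^\infty w_j(y)\,dy\ge e^{-C\log^2j}.
\end{equation}

Let $\varphi_j(y)=0$ for $y\le0$. For $y>0$, let $\varphi_j(y)/y$ be the probability that a three-dimensional Bessel process, started from $y$ at time $T_j$, exceeds $D_i$ at time $T_i$ for every $i\ge j$. The transition density of this process is $(y'/y)\mathsf p_T(y,y')$. Hence
\[
\varphi_j\le\gamma_{T_{j+1}-T_j}*\varphi_{j+1},\qquad0\le\varphi_j(y)\le y\one_{\{y>D_j\}}.
\]
If $y\ge j^{1/4}$, the probability of a failure at time $T_i$ is at most $e^{-cj^{1/4}}$ for $i-j\le j^{1/4}$, and at most $CD_i^3(i-j)^{-3/2}$ for larger $i$. These bounds sum to $o(1)$, so $\varphi_j\ge1$ on $[j^{1/4},\infty)$. By Lemma~\ref{lm-rec}, $\int\varphi_{i+1}w_{i+1}\ge\int\varphi_iw_i-\int|y|\eta_i$. Summing over $i\ge j$ gives
\[
\mathfrak m\ge\int_{j^{1/4}}^\infty w_j(y)\,dy-Ce^{-c\log^3j}.
\]
By \eqref{eq-seed} this is positive for some $j$. The proof of Proposition~\ref{prop-tail} is complete.\qed

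\subsection{Domain decomposition}
We now prove Proposition~\ref{prop-univ}. It is enough to treat the case $b_i=\mu_L+O(1)$. Indeed, this case with $p=1$ shows that each maximum is tight around $\mu_L$, and the general case then follows by monotonicity.

Let $n=\log L$, $j=\lfloor(n-\sqrt n)/\log2\rfloor$ and $R=\lfloor\ell e^{6\kappa}\rfloor$. Grid lines with spacing $R+1$ cut $\Z^2$ into squares $\Pi$ of side-length $R$. Keep those that are contained in some $LS_i$ and are at distance at least $Le^{-\kappa}$ from $\Lambda_L^c$. In each of them, place cells on a grid with spacing $\ell+2r$, keeping those at distance at least $\ell e^{5\kappa}$ from $\Pi^c$. There are $O(e^{2\sqrt n})$ cells, and they cover all but $O(L^2e^{-\kappa})$ sites of $\bigcup_iLS_i$. By (A1), $\P(h^i_x\ge b_i)\le n^CL^{-2}$, so the uncovered sites can be ignored.

For a cell $B\subset LS_i$, write $b_B=b_i$, write $\pi_B=\pi_B^r(\Gamma^{\Lambda_L}-b_B)$, and understand $\pi^r_B$ and $W_j$ to refer to $h^i$. Since $L\le r^{1+\delta}$, (A2) shows that the probability in Proposition~\ref{prop-univ} equals $\E\prod_B(1-\pi_B)+o(1)$. Write $\Gamma^{\Lambda_L}=\Phi+\sum_\Pi\Gamma^\Pi$, and for $B\subset\Pi$ set
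\[
g\tau_B=\Var\Gamma^\Pi_{x_B},\qquad y_B=b_B-\Phi_{x_B}-2\sqrt g\,\tau_B .
\]
Then $\tau_B\in[\tau_j,\tau_j+3\kappa]$. We work on the event \eqref{eq-osc}, on which $\Phi$ oscillates by at most $e^{-\kappa}$ on each $B^r$. Lemma~\ref{lm-cell} gives
\begin{equation}\label{eq-pB}
p_B:=\E[\pi_B\mid\Phi]=(1+o(1))\,\ell^2e^{-2\tau_B-\alpha y_B}W_j(\tau_B,y_B)+O(r^{-\delta}).
\end{equation}
The additive errors sum to $o(1)$. Call $B$ \emph{good} if $j^{1/50}\le y_B\le j^{1/3}$.

We first discard the cells that are not good. Tilting the Gaussian variable $\Phi_{x_B}$ by $e^{\alpha\Phi_{x_B}}$ shows that, for $F\ge0$,
\[
\E\big[\ell^2e^{-2\tau_B-\alpha y_B}F(y_B)\big]\le C\ell^2L^2e^{-\alpha b_B}\,\E F(Y)\le C(\ell/L)^2n^{3/2}\,\E F(Y),
\]
where $Y$ is Gaussian with mean $O(\kappa)$ and variance of order $\sqrt n$. Let $F$ be $W_j(\tau_B,\cdot)$ restricted to the complement of $[j^{1/50},j^{1/3}]$. By \eqref{eq-upper}, the range $|Y|\le j^{1/50}$ contributes at most $CD_jj^{1/25}j^{-3/2}n^{-1/4}=o(n^{-3/2})$ to $\E F(Y)$. By \eqref{eq-crude}, the ranges $Y<-j^{1/50}$ and $Y>j^{1/3}$ contribute less than every power of $n$. So the expected sum of $p_B$ over cells that are not good is $o(1)$, and these cells can be removed from the product.

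Next let $B\ne B'$ be good cells in the same $\Pi$. We lower the levels to integers, and apply (A2) in $\Pi$ and then (A1). The two cells are at distance at least $r$, so
\[
\E[\pi_B\pi_{B'}\mid\Phi]\le e^{C\kappa-\alpha y_B-\alpha y_{B'}}+r^{-\delta}.
\]
On the other hand, \eqref{eq-pB} and \eqref{eq-asymp} give $p_B=e^{-\alpha y_B+O(\kappa)}$, and $\Pi$ contains $e^{O(\kappa)}$ cells. Since $\kappa=o(j^{1/50})$, Bonferroni's inequalities show that, uniformly,
\[
1-\E\Big[\prod_{B\subset\Pi\text{ good}}(1-\pi_B)\,\Big|\,\Phi\Big]=(1+o(1))\sum_{B\subset\Pi\text{ good}}p_B=o(1).
\]
Given $\Phi$, the squares $\Pi$ contribute independently. Also $\sup_{x\ge0}|e^{-(1+o(1))x}-e^{-x}|=o(1)$. We conclude that
\begin{equation}\label{eq-final}
\P\Big(\max_{LS_i}h^i<b_i\ \text{ for all } i\Big)=\E\exp\Big(-\sum_i\mathfrak c(h^i)\sum_{B\subset LS_i\text{ good}}\ell^2\tau_B^{-3/2}y_Be^{-2\tau_B-\alpha y_B}\Big)+o(1).
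\end{equation}

The expectation on the right depends on the families only through the numbers $\mathfrak c(h^i)$. For the family $\lfloor\Gamma+\theta\rfloor$ we have $q_j(u)=\P(\max_B\Gamma^{B^+}\ge u-\theta)$. So \eqref{eq-asymp} gives $\mathfrak c(\lfloor\Gamma+\theta\rfloor)=e^{\alpha\theta}\mathfrak c(\lfloor\Gamma\rfloor)$. Define
\[
c(h)=\mathfrak c(h)/\mathfrak c(\lfloor\Gamma\rfloor),\qquad\theta_i=\alpha^{-1}\log c(h^i).
\]
Applying \eqref{eq-final} also to $(\lfloor\Gamma+\theta_i\rfloor)_i$, we see that its left side equals
\[
\P\Big(\max_{LS_i}\Gamma^{\Lambda_L}<b_i-\theta_i\ \text{ for all } i\Big)+o(1).
\]
Now \eqref{eq-BL} gives Proposition~\ref{prop-univ}. The case $p=1$ also shows that $c(h)$ does not depend on the choice of kernels.\qed

\section{Proof of Theorem~\ref{thm-process}}\label{sec-process}
\subsection{Laplace functionals}
The Laplace functionals of the extremal process are distribution functions of maxima of other admissible fields. Let $\mc F$ be the set of non-decreasing functions $F:\Z\to[0,\infty]$ that equal $0$ near $-\infty$ and $\infty$ near $+\infty$. For $F\in\mc F$, let $\xi^F$ be a field of i.i.d.\ bounded integer variables, independent of $m$, with $\P(\xi_x^F<-k)=e^{-F(k)}$. For any set $B$ and integer $b$,
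\[
\P\Big(\max_B(m+\xi^F)<b\,\Big|\,m\Big)=\exp\Big(-\sum_{x\in B}F(m_x-b)\Big).
\]
With independent fields $\xi^{F_i}$, the families $m+\xi^{F_i}$ are jointly admissible: we add $\xi^{F_i}$ to the output of the kernels for $m$. Write $c(F)=c(m+\xi^F)$. Proposition~\ref{prop-univ} gives
\begin{equation}\label{eq-Laplace}
\E\exp\Big(-\sum_i\sum_{x\in LS_i}F_i(m_x-b)\Big)=\E\exp\Big(-e^{-\alpha(b-\mu_L)}\sum_ic(F_i)Z(S_i)\Big)+o(1).
\end{equation}
Comparing the levels $b$ and $b+1$ shows that $c(F(\cdot-1))=e^{-\alpha}c(F)$. In particular, $c(\infty\cdot\one_{[k,\infty)})=c_*e^{-\alpha k}$.

\begin{claim}\label{claim-tight}
Fix $k\in\Z$ and let $F_n=n^{-1}\one_{[k,n)}+\infty\cdot\one_{[n,\infty)}$. Then $c(F_n)\to0$ as $n\to\infty$.
\end{claim}

\begin{proof}
We have $\xi^{F_n}\le-k$. So the constants in \eqref{eq-crude} and \eqref{eq-moment} for $m+\xi^{F_n}$ can be chosen independently of $n$. Moreover $\xi_x^{F_n}\to-\infty$ in probability. For fixed $j$, this implies that $q_j\to0$ pointwise, and so $\int yw_j\to0$ by dominated convergence. Thus $\limsup_nc(F_n)\le Cj^{-1/3}$ for every large $j$.
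\end{proof}

\subsection{The cluster law}
For each $j$, take a cell $B$, the square $\Lambda=B^{\lceil\ell e^{5\kappa}\rceil}$, and $g\tau=\Var\Gamma^\Lambda_{x_B}$. Let $b=\lfloor2\sqrt g\,\tau+j^{1/4}\rfloor$. Define a measure on point measures $\mc N$ on $\Z$ by
\[
\nu_j=c_*\,\frac{\P\big(\sum_{x\in B}\delta_{m^\Lambda_x-b}\in\cdot\,\big)}{\P(\max_Bm^\Lambda\ge b)} .
\]
Apply Lemma~\ref{lm-cell} and \eqref{eq-asymp} to $m$ and to $m+\xi^F$. This gives $\int(1-e^{-\langle\mc N,F\rangle})\,d\nu_j\to c(F)$ for all $F\in\mc F$.

For fixed $k$, consider the image of $\nu_j$ under restriction of $\mc N$ to $[k,\infty)$, with the zero configuration removed. These are measures on a countable set, and their masses tend to $c_*e^{-\alpha k}$. They are tight by Claim~\ref{claim-tight}, since only finitely many restricted configurations have $\langle\mc N,F_n\rangle\le1$. Along a subsequence they converge for every $k$, and the limits are consistent. They define a $\sigma$-finite measure $\nu$ on non-zero point measures with finitely many points in each $[k,\infty)$, such that
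\[
c(F)=\int\big(1-e^{-\langle\mc N,F\rangle}\big)\,d\nu,\qquad F\in\mc F .
\]

These integrals determine $\nu$. Indeed, for every $k$ they give the joint Laplace transform of the counts $(\mc N[k',\infty))_{k'\ge k}$ on the set $\{\mc N[k,\infty)>0\}$, which has finite measure. The relation $c(F(\cdot-1))=e^{-\alpha}c(F)$ therefore transfers to $\nu$, and gives
\[
\nu=c_*(1-e^{-\alpha})\sum_{k\in\Z}e^{-\alpha k}\,\mathrm{Law}(\mc D\text{ shifted by }k),
\]
where $\mc D$ has the law $\nu$ conditioned on the largest point being $0$.

Take $b=\lfloor\mu_L\rfloor$ in \eqref{eq-Laplace}. The right side converges to the Laplace functional of the process in Theorem~\ref{thm-process}, evaluated at $\sum_i\one_{S_i}\otimes F_i$. By tightness of the maximum, the level beyond which $F_i=\infty$ can be sent to infinity. Hence the numbers of points in the sets $S_i\times[k,\infty)$ converge jointly in law. The sides of the $S_i$ carry no points in the limit. By (A1), with high probability they carry no points above a fixed level for large $L$ either. Taking the $S_i$ from finer and finer grids proves Theorem~\ref{thm-process}.\qed

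\appendix
\section{Appendix: Proof of Theorem~\ref{thm-RG}}
All constants in this appendix are absolute. Let $M=10^4$ and $\ell_k=M^k$, and let $n$ be the largest integer with $\ell_n\sqrt t\le1$. We choose a large constant $b$, then a much larger constant $H\ge2M$, and finally take $\beta$ small. Let $\epsilon=e^{-1/\beta}$.

Adding independent Gaussians of variance $1/(10\beta)$ to $\zeta$ produces a field with covariance $\beta^{-1}G_t$. Therefore
\begin{equation}\label{eq-start}
\Theta(\psi)=\mathrm{const}\cdot\E\prod_{x\in\Lambda}\vartheta(\zeta_x+\psi_x),\qquad
\vartheta(u)=\sum_{m\in\Z}\gamma_{1/(10\beta)}(u-m)=\sum_{q\in\Z}e^{-\pi^2q^2/(5\beta)}e^{2\pi iqu}.
\end{equation}
We shall modify the integrand one scale at a time. The law of $\zeta$ never changes.

\subsection{Polymers and potentials}
A \emph{$k$-block} is a set $\ell_kx+\{0,\dots,\ell_k-1\}^2$ with $x\in\Z^2$. A \emph{$k$-polymer} is a finite, non-empty, connected union $X$ of $k$-blocks, and $|X|$ is its number of blocks. We call $X$ \emph{small} if $|X|\le100$, and \emph{large} otherwise.

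Let $\hat X$ be the $(k+1)$-polymer formed by the $(k+1)$-blocks that meet $X$, together with their eight neighbors. There is a walk of length at most $2|X|$ through all blocks of $X$. Cutting it into pieces of length $M$ shows that $|\hat X|\le16(1+2|X|/M)$. So
\begin{equation}\label{eq-geometry}
|\hat X|\le16\ \text{ if $X$ is small},\qquad|\hat X|\le|X|/5\ \text{ if $X$ is large}.
\end{equation}

Let $z=(\zeta,\psi)\in\mathbb C^\Lambda\times\mathbb C^\Lambda$, extended by zero. Let $|z|_X$ be the maximum of $|\nabla_t\zeta|$ and $|\nabla_t\psi|$ over the sites and edges contained in $X$. Define the convex domains
\[
\mc T_k(X,\rho)=\{z:\ell_k|\Im z|_X<\rho\},\qquad
\Omega_k(X)=\{z\in\mc T_k(X,H):|\Im(\zeta+\psi)|<H\text{ on }X\}.
\]
A \emph{$k$-potential} is a finite sum $W=\sum_XW_X$ over $k$-polymers with the following properties. Each $W_X$ depends only on $z|_X$, is bounded and holomorphic on $\Omega_k(X)$, is real for real $z$, and has period $1$ in each $\psi_x$. We set
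\[
\|W_X\|=\sup_{\Omega_k(X)}|W_X|,\qquad\|W\|_k=\max_x\sum_{X\ni x}e^{3|X|}\|W_X\| .
\]
Since $\pi^2/5>1$, the function $W^{(0)}=\sum_{x\in\Lambda}\log\vartheta(\zeta_x+\psi_x)$ is a $0$-potential with $\|W^{(0)}\|_0\le\epsilon$ for small $\beta$.

\subsection{The neutral part}
Let $W$ be a $k$-potential with $k\le n$, and let $X$ be small. Let $X^*=X^{3\ell_k}$, which is again a $k$-polymer. Any two of its sites are joined in $X^*$ by a path of at most $300\ell_k$ edges. So for $z\in\mc T_k(X^*,H/1000)$, the function $\Im(\zeta+\psi)$ varies by less than $H$ on $X^*$.

If $X^*\not\subset\Lambda$, then $z$ vanishes somewhere on $X^*$, and so $\mc T_k(X^*,H/1000)\subset\Omega_k(X)$. In this case we set $U_X=W_X$.

If $X^*\subset\Lambda$, we call $X$ \emph{interior} and define the components of charge $q\in\Z$ by
\[
W_X^q(\zeta,\psi)=\int_0^1W_X(\zeta,\psi+\theta)e^{-2\pi iq\theta}\,d\theta .
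\]
They are bounded by $\|W_X\|$ on $\Omega_k(X)$. They satisfy
\begin{equation}\label{eq-charge}
W_X^q(\zeta,\psi+\theta)=e^{2\pi iq\theta}W_X^q(\zeta,\psi)
\end{equation}
for every complex $\theta$ such that both points lie in $\Omega_k(X)$. In particular, $W_X=\sum_qW_X^q$ with uniform convergence for real $z$. We fix $x_0\in X$ and set $U_X(z)=W_X^0(\zeta,\psi-\zeta_{x_0}-\psi_{x_0})$. For real $z$ this equals $W_X^0(z)$.

In both cases $U_X$ depends only on $z|_X$, is real for real $z$, and is holomorphic and bounded by $\|W_X\|$ on $\mc T_k(X^*,H/1000)$. The \emph{neutral part} of $W$ is the sum of the $U_X$ over all small $X$.

\begin{lemma}\label{lm-step}
Let $k<n$. For $l\le k$, let $W^{(l)}$ be an $l$-potential with $\|W^{(l)}\|_l\le\epsilon\ell_l^{-10}$ and neutral part $U^{(l)}$. Let $U=U^{(0)}+\dots+U^{(k)}$. Then there is a $(k+1)$-potential $W^{(k+1)}$ with $\|W^{(k+1)}\|_{k+1}\le\epsilon\ell_{k+1}^{-10}$ such that, for all real $\psi$,
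\[
\E\,e^{U+W^{(k)}-U^{(k)}}=\E\,e^{U+W^{(k+1)}}.
\]
\end{lemma}

We first deduce the theorem. By \eqref{eq-start} and induction, the required identity holds with
\[
\mc U=U^{(0)}+\dots+U^{(n-1)}+W^{(n)}.
\]
Since $\ell_n\sqrt t>1/M$ and $H\ge2M$, we have $\mc T_n(X,1)\subset\Omega_n(X)$. So $\mc U$ is a sum of terms $\mc U_{l,Y}$, indexed by $l\le n$ and $l$-polymers $Y$, each holomorphic on $\mc T_l(Y,1)$. Their suprema on these domains satisfy $\sum_{Y\ni x}e^{|Y|}\|\mc U_{l,Y}\|\le C\epsilon\ell_l^{-10}$. For $q\le4$, Cauchy's estimate at a real point gives
\[
|\mc U_{l,Y}^{(q)}[z_1,\dots,z_q]|\le C\|\mc U_{l,Y}\|\,\ell_l^q\prod_i|z_i|_Y .
\]
Bound $|z_i|_Y$ by the $\ell^{p_i}$ norm of $\nabla_tz_i$ on $Y$, and apply H\"older's inequality to the sum over $Y$. The result is $C\epsilon\ell_l^{q-10}\prod_i\|\nabla_tz_i\|_{p_i}$, which is summable in $l$. This proves property 1. Property 2 follows in the same way, because a $t$-weight varies by at most $|Y|$ on $Y$.

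It remains to prove Lemma~\ref{lm-step}. We write $W=W^{(k)}$.

\subsection{Spin waves}
Let $X$ be small and interior. Define
\[
a'=\frac b{1-t/10}\min\Big\{1,\Big(2-\frac{\dist(\cdot,X)}{\ell_k}\Big)_+\Big\},\qquad a=a'-\tfrac1{10}\nabla_t^*\nabla_ta' .
\]
Both functions are supported in $X^{2\ell_k}\subset\Lambda$, and $a=b$ on $X$. Moreover $|\nabla_ta|,|\nabla_ta'|\le Cb/\ell_k$ and $\mathsf C^{-1}a=\beta\nabla_t^*\nabla_ta'$.

Let $q\ne0$, and let $\pm$ be its sign. Shift the contour of integration by $\zeta\mapsto\zeta\pm ia$, and use \eqref{eq-charge}. For real $\psi$, and for any bounded $F$ that does not depend on the values of $\zeta$ in $\hat X$, this gives
\begin{equation}\label{eq-shift}
\E\big[e^UW_X^q\,F\big]=\E\big[e^U\widetilde W_X^q\,F\big],
\end{equation}
where
\begin{align*}
\widetilde W_X^q(z)&=e^{-2\pi|q|b}\,W_X^q(\zeta\pm ib,\psi\mp ib)\,e^{S^\pm(z)},\\
S^\pm(z)&=U(\zeta\pm ia,\psi)-U(\zeta,\psi)\mp i\beta\langle\nabla_t\zeta,\nabla_ta'\rangle+\tfrac\beta2\langle\nabla_ta,\nabla_ta'\rangle .
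\end{align*}
We now show that $\widetilde W_X^q$ depends only on $z|_{\hat X}$, and is holomorphic and small on $\Omega_{k+1}(\hat X)$. The same estimates show that the integrand is bounded and holomorphic throughout the contour shift.

Let $z\in\Omega_{k+1}(\hat X)$. The point $(\zeta\pm ib,\psi\mp ib)$ lies in $\Omega_k(X)$, because the sum of its components is unchanged and $\ell_k\sqrt t\le1/M$. The last two terms of $S^\pm$ have real part at most $C\beta b(H+b)$.

Only the terms $U_Y^{(l)}$ with $Y$ meeting $\supp a$ contribute to the difference of $U$. For these, $Y^*\subset X^{105\ell_k}\subset\hat X$. Let $z'$ be either $z$ or $(\zeta\pm ia,\psi)$. Since $H$ is much larger than $b$,
\[
\ell_l|\Im z'|_{Y^*}\le\frac{\ell_l}{\ell_k}\Big(\frac HM+Cb\Big)\le\frac{\ell_l}{2\ell_k}\cdot\frac H{1000}.
\]
Expand $u\mapsto U_Y^{(l)}(\Re z+u\Im z')$ in a power series, and evaluate it at $u=i$. The coefficients are real, so the linear term is purely imaginary. Hence
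\[
\big|\Re U_Y^{(l)}(z')-U_Y^{(l)}(\Re z)\big|\le\|W_Y^{(l)}\|\,(\ell_l/\ell_k)^2 .
\]
The support of $a$ meets at most $C(\ell_k/\ell_l)^2$ $l$-blocks. So the difference of $U$ has real part at most $C\sum_l\epsilon\ell_l^{-10}\le C\epsilon$.

Thus $|e^{S^\pm}|\le2$ for small $\beta$. The sum $\widetilde W_X=\sum_{q\ne0}\widetilde W_X^q$ then satisfies
\begin{equation}\label{eq-gain}
\sup_{\Omega_{k+1}(\hat X)}|\widetilde W_X|\le e^{-b}\|W_X\| .
\end{equation}
It is periodic in $\psi$. It is real for real $z$, because the terms with charges $q$ and $-q$ are conjugate.

\subsection{Cluster expansion}
Let $R_X=W_X$ for large $X$, and $R_X=W_X-W_X^0$ for small interior $X$. For real $z$ we have $W-U^{(k)}=\sum_XR_X$, with the sum taken over these two classes. Expand
\[
e^{\sum_XR_X}=\sum_{\mc X}\prod_{X\in\mc X}(e^{R_X}-1),
\]
and split each family $\mc X$ into its connected components for the relation $\hat X\cap\hat X'\ne\emptyset$. The \emph{support} of a component is the union of its sets $\hat X$. It is a $(k+1)$-polymer, and distinct components have disjoint supports.

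Suppose a component consists of a single small $X$. By \eqref{eq-shift}, we may replace its factor $e^{R_X}-1$ by $\widetilde W_X+(e^{R_X}-1-R_X)$ without changing the expectation against $e^U$. We do this for each such component in turn. Let $F_Y$ be the sum of the resulting weights of all connected families with support $Y$. Then
\begin{equation}\label{eq-gas}
\E\,e^{U+W-U^{(k)}}=\E\Big[e^U\sum_{\{Y_1,\dots,Y_p\}\text{ disjoint}}\ \prod_iF_{Y_i}\Big].
\end{equation}
Let $\|F_Y\|$ be the supremum of $|F_Y|$ on $\Omega_{k+1}(Y)$. We claim that
\begin{equation}\label{eq-activity}
A:=\max_x\sum_{Y\ni x}e^{4|Y|}\|F_Y\|\le M^{-10}\|W\|_k .
\end{equation}

If $x\in\hat X$, then $X$ contains one of $9M^2$ given $k$-blocks. Hence $\sum_{X:\,x\in\hat X}e^{3|X|}\|W_X\|\le9M^2\|W\|_k$. By \eqref{eq-geometry} and \eqref{eq-gain}, the families with one member contribute at most
\[
9M^2\big(2e^{-200}+e^{64}(e^{-b}+C\epsilon)\big)\|W\|_k
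\]
to $A$. The first term comes from large $X$, and the second from small $X$. This is at most $\frac12M^{-10}\|W\|_k$ if $b$ is large and $\beta$ is small.

For the other families, let $\eta=\max_x\sum_{X:\,x\in\hat X}e^{5|\hat X|}\|e^{R_X}-1\|$. By \eqref{eq-geometry}, $\eta\le C\|W\|_k\le1$, and we may assume $\eta>0$. The weights $u_X=\eta^{-1}e^{4|\hat X|}\|e^{R_X}-1\|$ satisfy
\[
\sum_{X':\,\hat X'\cap\hat X\ne\emptyset}u_{X'}e^{|\hat X'|}\le|\hat X| .
\]
By induction on the depth of a spanning tree, the sum of $\prod_{X'}u_{X'}$ over the connected families containing $X$ is at most $u_Xe^{|\hat X|}$. So the sum over connected families whose support contains $x$ is at most $1$. It follows that the families with two or more members contribute at most $\eta^2\le C\epsilon\|W\|_k$ to $A$. This proves \eqref{eq-activity}.

Finally we use the cluster expansion (\cite{KP86}, in the form of \cite[Theorem 5.4]{FV17}). Since $A\le1$, the sum in \eqref{eq-gas} is the exponential of an absolutely convergent series
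\[
\sum_{p\ge1}\sum_{Y_1,\dots,Y_p}\varphi(Y_1,\dots,Y_p)\prod_iF_{Y_i}.
\]
The coefficients $\varphi$ are real, and vanish unless the intersection graph of the $Y_i$ is connected. The same theorem, applied to the weights $e^{3|Y|}\|F_Y\|$, gives
\[
\sum_{p\ge1}\ \sum_{Y_1,\dots,Y_p:\ x\in\bigcup_iY_i}|\varphi(Y_1,\dots,Y_p)|\prod_ie^{3|Y_i|}\|F_{Y_i}\|\le A .
\]
Let $W_Y^{(k+1)}$ be the sum of the terms of the series with $\bigcup_iY_i=Y$. This defines a $(k+1)$-potential with norm at most $A\le\epsilon\ell_{k+1}^{-10}$, and Lemma~\ref{lm-step} follows.\qed

\begin{thebibliography}{99}\small
\bibitem{AHPS} M. Aizenman, M. Harel, R. Peled and J. Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.
\bibitem{BH22} R. Bauerschmidt and M. Hofstetter. Maximum and coupling of the sine-Gordon field. \emph{Ann. Probab.} 50, 2022.
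\bibitem{BPR} R. Bauerschmidt, J. Park and P.-F. Rodriguez. The Discrete Gaussian model, I and II. \emph{Ann. Probab.} 52:1253--1359 and 1360--1398, 2024.
\bibitem{BiH} M. Biskup and H. Huang. A limit law for the maximum of subcritical DG model on a hierarchical lattice. arXiv:2309.09389.
\bibitem{BL16} M. Biskup and O. Louidor. Extreme local extrema of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 345, 2016.
\bibitem{BL18} M. Biskup and O. Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330, 2018.
\bibitem{BL20} M. Biskup and O. Louidor. Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 375, 2020.
\bibitem{BDG01} E. Bolthausen, J.-D. Deuschel and G. Giacomin. Entropic repulsion and the maximum of the two-dimensional harmonic crystal. \emph{Ann. Probab.} 29, 2001.
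\bibitem{BDZ16} M. Bramson, J. Ding and O. Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69, 2016.
\bibitem{CS14} J. G. Conlon and T. Spencer. A strong central limit theorem for a class of random surfaces. \emph{Comm. Math. Phys.} 325, 2014.
\bibitem{DH00} J. Dimock and T. R. Hurd. Sine-Gordon revisited. \emph{Ann. Henri Poincar\'e} 1, 2000.
\bibitem{DRZ17} J. Ding, R. Roy and O. Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. \emph{Ann. Probab.} 45, 2017. Numbering as in arXiv:1503.04588.
\bibitem{DZ14} J. Ding and O. Zeitouni. Extreme values for two-dimensional discrete Gaussian free field. \emph{Ann. Probab.} 42, 2014.
\bibitem{FV17} S. Friedli and Y. Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.
\bibitem{FS81} J. Fr\"ohlich and T. Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81, 1981.
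\bibitem{GS} C. Garban and A. Sep\'ulveda. Quantitative bounds on vortex fluctuations in 2d Coulomb gas and maximum of the integer-valued Gaussian free field. arXiv:2012.01400.
\bibitem{GHM} H.-O. Georgii, O. H\"aggstr\"om and C. Maes. The random geometry of equilibrium phases. In \emph{Phase Transitions and Critical Phenomena}, vol.~18, 2001.
\bibitem{KP86} R. Koteck\'y and D. Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103, 1986.
\bibitem{LL10} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{LMS16} E. Lubetzky, F. Martinelli and A. Sly. Harmonic pinnacles in the Discrete Gaussian model. \emph{Comm. Math. Phys.} 344, 2016.
\bibitem{MS77} O. A. McBryan and T. Spencer. On the decay of correlations in $SO(n)$-symmetric ferromagnets. \emph{Comm. Math. Phys.} 53, 1977.
\bibitem{NRR17} J. Nolen, J.-M. Roquejoffre and L. Ryzhik. Convergence to a single wave in the Fisher--KPP equation. \emph{Chinese Ann. Math. Ser. B} 38, 2017.
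\bibitem{OAI} OpenAI. BKT universality for height and planar spin fields. Preprint, github.com/openai/math, 2026.
\bibitem{Park} J. Park. Central limit theorem for multi-point functions of the 2D Discrete Gaussian model at high temperature. arXiv:2211.14367.
\bibitem{RS17} O. Regev and N. Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31, 2017.
\bibitem{W19} M. Wirth. Maximum of the integer-valued Gaussian free field. arXiv preprint, 2019.
\end{thebibliography}

\end{document}
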